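\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{asn}{Assumption (H)}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Md}{\mathbb M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Gb}{\boldsymbol G}
\newcommand{\BB}{\boldsymbol B}
\newcommand{\Bb}{\bar{\boldsymbol B}}
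\newcommand{\bb}{\bar{\boldsymbol b}}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sym}{{\operatorname{sym}}}
\newcommand{\Skew}{{\operatorname{skew}}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Stochastic homogenization of moving suspensions]{Stochastic homogenization of moving suspensions\\at fixed volume fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the macroscopic dynamics of a random suspension of spheres carried by a Stokes flow, at fixed volume fraction. The spheres are rigid, except that rigidity is replaced by a large finite viscosity for those that come very close to a neighbor. On a time interval independent of the particle size, the fluid velocity converges at an algebraic rate to the solution of a Stokes system with memory: the viscosity is a deterministic functional of the past velocity gradients along trajectories. This functional is the infinite-volume limit of Stokesian dynamics in a deforming periodic box, and to all orders in the strain it does not depend on the threshold or on the viscosity used for near contacts. The main step is to propagate stretched exponential corrector bounds along the dynamics, with no assumption at positive times. We do this by combining a weak--strong stability estimate with concentration of measure.

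\bigskip\noindent
{\sc MSC-class:} 35R60; 76M50; 76T20; 76D07; 76A05.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The motion of inertialess rigid spheres in a viscous fluid is governed by a steady Stokes problem whose geometry is transported by its own solution. Let $d\ge2$ and let $\mathcal I_\e(t)=\bigcup_nB_\e(X_n(t))$ be a union of disjoint balls in the torus $\T^d$. Given a body force $f$ with zero mean, the velocity $u_\e$ and the symmetric stress $\sigma_\e$ solve at each time
\begin{equation}\label{eq:intro1}
\left\{\begin{array}{ll}
-\Div\sigma_\e=f,\quad\Div u_\e=0,&\text{in $\T^d$},\\
\sigma_\e=2\D(u_\e)-P_\e\Id,&\text{in $\T^d\setminus\mathcal I_\e(t)$},\\
\D(u_\e)=0,&\text{in $\mathcal I_\e(t)$},
\end{array}\right.
\end{equation}
where the first equation includes the balance of forces and torques on the particles. The centers then move according to
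\begin{equation}\label{eq:intro2}
\dot X_n=u_\e(t,X_n).
\end{equation}
We study the limit $\e\downarrow0$ when the initial centers are random and their number is of order $\e^{-d}$, so that the volume fraction does not vanish.

\medskip
For frozen positions, problem~\eqref{eq:intro1} is well understood. Duerinckx and Gloria proved that it homogenizes to a Stokes problem with an effective viscosity~\cite{DG19}, and then established large-scale regularity, corrector estimates, and optimal rates~\cite{DG21}; see~\cite{D20,DG21a} for weaker separation conditions. These results take the law of the microstructure as an input. In a flowing suspension that law is an unknown, and its response to the flow is the source of non-Newtonian behavior. Coupling homogenization with the dynamics~\eqref{eq:intro2} is put forward as an open problem in~\cite{DG22,D23}. We solve it for short times and with regularized near contacts. There are two parts.
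\begin{enumerate}[(I)]
\item We construct the constitutive law. The suspension is placed in a periodic box of size $L$, which is deformed with a prescribed velocity gradient $E(t)$. We prove corrector estimates at positive times that are uniform in $L$, and we show that the instantaneous viscosity of the box converges to a deterministic functional $\Bb_t[E]$ of the history of $E$, cf.~Theorems~\ref{th:cor} and~\ref{th:law}.
\smallskip\item We prove that $u_\e$ converges at an algebraic rate to the solution of
\begin{equation}\label{eq:macro}
\left\{\begin{array}{l}
-\Div(2\bb\D(\bar u))+\nabla\bar P=f,\qquad\Div\bar u=0,\\[1mm]
\bb(t,\bar\Phi_t(a))=\Bb_t\big[s\mapsto\nabla\bar u(s,\bar\Phi_s(a))\big],
\end{array}\right.
\end{equation}
where $\bar\Phi$ is the flow of $\bar u$, cf.~Theorem~\ref{th:hom}. The suspension thus behaves as a simple material with memory in the sense of Noll~\cite{Noll}.
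\end{enumerate}

The two restrictions are as follows. First, the total strain must be below a constant, which is independent of $\e$. Second, a sphere whose distance to a neighbor falls below $2\delta\e$ is treated as a very viscous inclusion, as in the fluid particle method of Tanaka and Araki~\cite{TA}, and such spheres may overlap. The parameter $\delta>0$ can be arbitrarily small, but our constants depend on it, and we do not treat $\delta=0$. Simulations also require some treatment of near contacts, since gaps collapse in purely hydrodynamic computations~\cite{BM}. We show that the regularization affects at most $C\exp(-t^{-3/2}/C)$ particles per unit microscopic volume, and that changing its threshold or its viscosity modifies $\Bb_t$ by at most the same amount.

\medskip
Earlier derivations of macroscopic dynamics from~\eqref{eq:intro1}--\eqref{eq:intro2} are perturbative in the volume fraction. Mean-field limits for sedimentation were obtained in~\cite{Hofer,Mecherbet}, Einstein's correction was included in~\cite{HS}, and Doi-type models were derived in~\cite{D23}. The results that see the effective viscosity require the volume fraction times the logarithm of the number of particles to be small, and mean-field descriptions cannot be pushed much further~\cite{HMS}. The closest work for random data is that of G\'erard-Varet and H\"ofer~\cite{GVH}. They start from a stationary ergodic process and identify, again at vanishing volume fraction, the first correction that depends on the microstructure. At fixed volume fraction, L\'evy and Sanchez-Palencia~\cite{LSP} gave a formal two-scale analysis for locally periodic arrays; see also the monograph~\cite{Khruslov}, whose approach goes through model problems with fixed particles. The periodic box in~(I) is the setting of Stokesian dynamics with Lees--Edwards conditions~\cite{BB,LE}. We know of no previous result on the existence of its infinite-volume limit, nor on the macroscopic limit of a moving random suspension at fixed volume fraction.

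\medskip
Three obstacles separate this problem from the steady theory.
\begin{enumerate}[\quad---]
\item Nothing is known about mixing at positive times. The sensitivity of the configuration to its initial data involves the exponential of the corrector gradient, which obstructs the buckling argument of~\cite{DG21}. We use concentration of measure~\cite{Talagrand} instead: outside a very small event, the initial datum differs from a \emph{typical} one on a sparse set. We then compare the two evolutions by a stability estimate in which only the gradient of the typical solution is exponentiated.
\smallskip\item There is no uniform Lipschitz bound on the velocity, so two nearby evolutions may be completely rearranged in rare places. We measure their distance by a truncated pointwise gradient of the map that sends one to the other. This borrows from the Lagrangian estimates of Crippa and De Lellis~\cite{CDL} and from Lipschitz truncation~\cite{AF}.
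\smallskip\item Concentration requires the stability estimate to hold with weights $|x|^{-\beta}$, $\beta>\frac d2$, hence some large-scale regularity in the spirit of~\cite{AS,GNO} at positive times. We transfer it from the initial configuration. The Lipschitz estimate of~\cite{DG21}, under mere ergodicity, is the only result of homogenization theory that we use. Logarithmic losses are absorbed by time-dependent exponents, as for transport by log-Lipschitz fields~\cite{BC}.
\end{enumerate}

\subsection*{Notation}
\begin{enumerate}[\quad$\bullet$]
\item $\Md_0$ and $\Md_0^\Sym$ are the spaces of trace-free and of symmetric trace-free matrices. We write $\D(u)=(\nabla u)^\Sym$ and $\dev\sigma=\sigma-\frac1d(\Tr\sigma)\Id$. The divergence of a tensor acts on its last index.
\item $B_\ell(x)$ is the open ball of center $x$ and radius $\ell$, $B(x)=B_1(x)$, $B=B(0)$, and $Q_L=[-\frac L2,\frac L2)^d$. The sizes $L,N$ are integers larger than a constant $L_0$.
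\item We set $\|h\|_{x,\ell}=(\fint_{B_\ell(x)}|h|^2)^{1/2}$, $[h]_2(x)=\|h\|_{x,1}$, and $\Mc h(x)=\sup_{\ell\ge1}\fint_{B_\ell(x)}|h|$. If $h$ is periodic, $\fint h$ is its mean over a period and $\|h\|=(\fint|h|^2)^{1/2}$.
\item Constants $C,c,\gamma,T_0,L_0$, and those hidden in $\lesssim$ and $\simeq$, are positive and depend only on $d$ and on the objects $\delta,\phi,\chi,\Pc(\cdot),\Pm$ of Section~\ref{sec:model}. We decrease $\gamma,T_0$ and increase $L_0$ finitely many times.
\end{enumerate}

\section{Main results}

\subsection{Model and assumptions}\label{sec:model}
We rescale so that particles have unit radius. Fix $\delta\in(0,\frac1{10})$, a Lipschitz function $\phi\ge0$ on $\R^d$ that vanishes outside $B$ (and may be as large as we like inside), and a radial probability density $\chi\in C_c^\infty(B)$. A \emph{configuration} is a locally finite set $\Pc\subset\R^d$. For $x\in\Pc$, put
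\[\gap(x):=\dist(x,\Pc\setminus\{x\})-2,\qquad\vartheta_x:=1\wedge\big(2-\tfrac1\delta\gap(x)\big)_+.\]
The viscosity $\mu_\Pc$ equals $1$ outside $\bigcup_{x\in\Pc}B(x)$, and on this set
\begin{equation}\label{eq:mu}
\mu_\Pc(y):=\max\big\{\vartheta_x^{-1}+\phi(y-x)\,:\,x\in\Pc,\ y\in B(x)\big\}\in[1,\infty].
\end{equation}
A particle is thus rigid precisely when its gap is at least $2\delta$. A field $u\in H^1_{\rm loc}$ is \emph{admissible} if $\Div u=0$ and if $\D(u)=0$ on $\{\mu_\Pc=\infty\}$. If $\Pc$ is periodic with respect to a lattice, $f$ is periodic with zero mean, and $E_0\in\Md_0$, the \emph{steady problem} consists in finding an admissible $u$ such that $u-E_0x$ is periodic with zero mean and
\begin{equation}\label{eq:steady}
\fint2\mu_\Pc\D(u):\D(\varphi)=\fint f\cdot\varphi\qquad\text{for all periodic admissible $\varphi$},
\end{equation}
with the convention $\infty\cdot0=0$. Randomness enters only through the initial configuration.

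\begin{asn}
Let $\omega=(\omega_n)_{n\in\Z^d}$ be i.i.d.\ with values in a standard Borel space, and let $\omega\mapsto\Pc(\omega)$ be a measurable configuration such that for every $\omega$:
\begin{enumerate}[\quad$\bullet$]
\item \emph{Stationarity:} $\Pc(\omega_{\cdot+n})=\Pc(\omega)-n$ for all $n\in\Z^d$.
\item \emph{Finite range:} $\Pc(\omega)\cap[0,1)^d$ depends only on $(\omega_n)_{|n|\le\ell_0}$, for a fixed $\ell_0$.
\item \emph{Initial separation:} all gaps in $\Pc(\omega)$ are at least $3\delta$.
\end{enumerate}
\end{asn}

Mat\'ern's first and second hardcore processes are examples. The volume fraction is not assumed to be small. We write $\Pc^N$ for the configuration associated with the $N\Z^d$-periodic extension of $\omega|_{Q_N}$.

A \emph{history} is a map $E:[0,T_0]\to\Md_0$ with $|E|\le1$ and with finitely many discontinuities. It defines $F_t$ by $\dot F_t=E(t)F_t$, $F_0=\Id$. We call $(E,f)$ \emph{data of size $N$} if $E$ is a history and $f=0$, or if $E=0$ and $f$ is continuous, $N\Z^d$-periodic with zero mean at each time, and $|f|\le\frac1N$. The corresponding dynamics is
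\begin{equation}\label{eq:dyn}
\Pc_t=\Phi_t(\Pc^N),\qquad\partial_t\Phi_t=(\chi*u_t)\circ\Phi_t,\qquad\Phi_0=\id,
\end{equation}
where $u_t$ solves the steady problem for $(\Pc_t,E(t),f(t))$ and for the lattice $\Gamma_t:=F_tN\Z^d$. It is well-posed, cf.~Remark~\ref{rem:wp}. At the center of a rigid particle we have $\chi*u=u$. Hence, as long as all gaps are at least $2\delta$, this is the classical dynamics~\eqref{eq:intro1}--\eqref{eq:intro2}.

\subsection{Corrector estimates}
The \emph{cell dynamics} is the case $N=L$, $f=0$. For $E_0\in\Md_0$, let $u_{t,E_0}$ solve the steady problem for $(\Pc_t,E_0,0)$, so that $u_{t,E_0}-E_0x$ is the corrector of the configuration reached at time $t$. Let $\sigma_{t,E_0}$ be its stress, extended inside the particles as in Lemma~\ref{lem:stress}, and set $G_{t,E_0}:=(\nabla u_{t,E_0},\sigma_{t,E_0})$.

\begin{theor}[Corrector estimates along the dynamics]\label{th:cor}
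Under Assumption~{\rm(H)}, there is $T_0>0$ such that for all histories, all $L\ge L_0$, $t\le T_0$, $E_0\in\Md_0$, and $q\ge2$,
\begin{equation}\label{eq:moments}
\Big(\E\fint[G_{t,E_0}]_2^q\Big)^\frac1q\lesssim q^\frac23|E_0|.
\end{equation}
Moreover, the expected number of particles per period whose gap falls below $\frac52\delta$ at some time in $[0,t]$ is at most $CL^d\exp(-\frac1Ct^{-3/2})$.
\end{theor}

\subsection{The constitutive law}
The instantaneous viscosity of the box is the symmetric map $\BB_{L,t}[E]$ on $\Md_0^\Sym$ defined by
\[E_0:\BB_{L,t}[E]E_0=\fint\mu_{\Pc_t}|\!\D(u_{t,E_0})|^2,\qquad\text{that is,}\qquad2\BB_{L,t}[E]E_0=\fint\sigma_{t,E_0}.\]

\begin{theor}[Effective viscosity with memory]\label{th:law}
Under Assumption~{\rm(H)}, for each history $E$ and each $t\le T_0$ there is a deterministic symmetric map $\Bb_t[E]$ on $\Md_0^\Sym$, depending only on $E|_{[0,t)}$, such that $\Id\le\Bb_t[E]\le C\Id$ and the following hold.
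\begin{enumerate}[(i)]
\item \emph{Infinite-volume limit:} $\E\big|\BB_{L,t}[E]-\Bb_t[E]\big|\lesssim L^{-\gamma}$.
\smallskip\item \emph{Continuity:} there is a constant $C_*$ such that for all histories $E,E'$ and all $A\ge1$,
\[\big|\Bb_t[E]-\Bb_t[E']\big|\lesssim A\int_0^te^{C_*A(t-s)}|E(s)-E'(s)|\,ds+e^{-A}.\]
\item \emph{Role of the regularization:} if $\Bb'$ is obtained by using $(\delta',\phi')$ instead of $(\delta,\phi)$ in~\eqref{eq:mu}, with $\delta'\le\delta$, then $|\Bb_t[E]-\Bb'_t[E]|\le C\exp(-\frac1Ct^{-3/2})$, where $C$ and $T_0$ now also depend on $\delta',\phi'$.
\end{enumerate}
\end{theor}

By Theorem~\ref{th:cor}, with probability at least $1-C/L$ no particle is regularized before time $c(\log L)^{-2/3}$. On that event and in that time range, $\BB_{L,t}[E]$ is the viscosity produced by the classical dynamics.

\subsection{Quantitative homogenization result}
Let $f\in C([0,T_0]\times\T^d)^d$ have zero mean at each time, and let $\e=1/N$. We consider the dynamics~\eqref{eq:dyn} with data $(0,\e f(t,\e\cdot))$ and we set $u_\e(t,x):=\e u_t(x/\e)$.

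\begin{theor}[Macroscopic limit]\label{th:hom}
Under Assumption~{\rm(H)}, there is $c>0$ such that the following holds if $\|f\|_{\Ld^\infty}\le c$. System~\eqref{eq:macro} has a unique solution $\bar u\in C([0,T_0];C^1(\T^d))^d$ with zero mean such that $|\nabla\bar u|\le1$ and $|\nabla\bar u(t,x)-\nabla\bar u(t,y)|\le|x-y|^{1/2}$, and we have
\[\sup_{t\le T_0}\E\,\|u_\e(t)-\bar u(t)\|_{\Ld^2(\T^d)}^2\lesssim\e^\gamma.\]
In addition, the expected number of particles that are not rigid at time $t$ is at most $C\e^{-d}(\e^\gamma+\exp(-\frac1Ct^{-3/2}))$.
\end{theor}

The bound on $f$ is only a normalization. Multiplying the force by a constant amounts to rescaling time, so any bounded continuous force is covered up to time $cT_0/\|f\|_{\Ld^\infty}$.

\section{Estimates for the steady problem}\label{sec:steady}

In this section the configuration $\Pc$ is fixed and arbitrary. All lattices are of the form $FN\Z^d$ with $\det F=1$ and $|F-\Id|\le\frac1{10}$.

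\subsection{Stresses and residuals}
We call $x\in\Pc$ \emph{isolated} if $\gap(x)\ge\frac\delta2$, and we then set $B^+(x):=B_{1+\delta/4}(x)$ and $B^\circ(x):=B^+(x)\setminus\overline{B(x)}$. The balls $B^+(x)$ are disjoint and meet no other particle. Particles that are not isolated have $\vartheta_x=1$. Hence
\begin{equation}\label{eq:kappa}
\kappa_\Pc(y):=\frac1{\mu_\Pc(y)}=\frac1{\nu(y)}\prod_{x\in\Pc:\,y\in B(x)}\vartheta_x,\qquad\nu:=1+\max_{x\in\Pc}\vartheta_x\phi(\cdot-x)\simeq1.
\end{equation}
The \emph{residual} of a pair $G=(\nabla u,\sigma)$ is
\[\Rc_\Pc G:=2\D(u)-\kappa_\Pc(\dev\sigma)^\Sym+\sigma^\Skew.\]
It vanishes if and only if $\sigma$ is symmetric and $2\D(u)=\kappa_\Pc\dev\sigma$. We say that $u$ is a \emph{free flow} in an open set if it is admissible there and $\int\mu_\Pc\D(u):\D(\varphi)=0$ for all admissible $\varphi$ with compact support in that set.

We use three consequences of Bogovskii's construction~\cite[Section~III.3]{Galdi}. First, if $U$ is a ball, a shell $B^\circ(x)$, or a torus, and $\Div\sigma=0$ in $U$, then for $1<p<\infty$,
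\begin{equation}\label{eq:pressure}
\Big\|\sigma-\Big(\frac1d\fint_U\Tr\sigma\Big)\Id\Big\|_{\Ld^p(U)}\lesssim_p\|\dev\sigma\|_{\Ld^p(U)}.
\end{equation}
Second, a divergence-free $\varphi\in H^1(B(x))^d$ has a divergence-free extension $\bar\varphi\in H^1_0(B^+(x))^d$ with comparable norm. Third, if $h\in\Ld^2$ vanishes in the isolated particles (and has zero mean, in the periodic case), then $h=\Div u_1$ for some $u_1$ that is constant in each of them and satisfies $\|\nabla u_1\|_{\Ld^2}\lesssim\|h\|_{\Ld^2}$. To get $u_1$, start from $\nabla\triangle^{-1}h$ and subtract, for each isolated particle, the extension of its deviation from its mean on that particle.

The next lemma adapts the flux extension of~\cite{D20,DG21}.

\begin{lem}[Extended stress]\label{lem:stress}$ $
\begin{enumerate}[(i)]
\item If $u$ is a free flow in $B_{\ell+3}(z)$, $\ell\ge1$, there is a divergence-free $\sigma$ in $B_\ell(z)$ with $\Rc_\Pc(\nabla u,\sigma)=0$ and $\|\sigma\|_{z,\ell}\lesssim\|\nabla u\|_{z,\ell+3}$.
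\item Problem~\eqref{eq:steady} has a unique solution $u$. There is a periodic $\sigma$ with $-\Div\sigma=f$, $\fint\Tr\sigma=0$, $\Rc_\Pc(\nabla u,\sigma)=0$, and $\|(\nabla u,\sigma)\|\lesssim|E_0|+N\|f\|$.
\end{enumerate}
In case~(i), and in case~(ii) if $f=0$, every isolated $x$ with $B^+(x)$ in the domain satisfies
\begin{equation}\label{eq:inside}
\|\dev\sigma\|_{\Ld^2(B(x))}\lesssim\|\!\D(u)\|_{\Ld^2(B^\circ(x))},\qquad\|\sigma\|_{\Ld^2(B(x))}\lesssim\|\sigma\|_{\Ld^2(B^\circ(x))}.
\end{equation}
\end{lem}

\begin{proof}
Subtracting from the linear field the extensions of $E_0(\cdot-x)|_{B(x)}$ gives an admissible field. The Lax--Milgram theorem then yields $u$ in~(ii), together with its bound.

For isolated $x$ and divergence-free $\varphi\in H^1(B(x))^d$, consider $\int f\cdot\bar\varphi-\int_{B^\circ(x)}2\D(u):\D(\bar\varphi)$. By the equation, this does not depend on the extension and vanishes on rigid motions. By Korn's inequality, it therefore equals $\int_{B(x)}2\nu\D(w_x):\D(\varphi)$ for some divergence-free $w_x$, and $\|\!\D(w_x)\|_{\Ld^2(B(x))}\lesssim\|\!\D(u)\|_{\Ld^2(B^\circ(x))}+\|f\|_{\Ld^2(B^+(x))}$. We have $\D(u)=\vartheta_x\D(w_x)$ in $B(x)$: this is clear if $\vartheta_x=0$, and otherwise $\bar\varphi$ is an admissible test function.

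Define $\dev\sigma$ as $2\nu\D(w_x)$ in the isolated particles and as $2\nu\D(u)$ elsewhere. Any divergence-free test function $\varphi$ is a sum of extensions as above and of a field that vanishes in the isolated particles. Hence $\int\dev\sigma:\nabla\varphi=\int f\cdot\varphi$, and de Rham's theorem provides the trace of $\sigma$. The remaining bounds follow from~\eqref{eq:pressure}, applied to $\sigma+\nabla\triangle^{-1}f$ if $f\ne0$.
\end{proof}

\begin{lem}[Control by the residual]\label{lem:res}
Let $G=(\nabla u,\sigma)$ with $\Div\sigma=0$, and let $g=\Rc_\Pc G$.
\begin{enumerate}[(i)]
\item If $\Pc,u,\sigma$ are periodic, then $\|\nabla u\|\lesssim\|g\|$.
\item If $G$ is defined in $B_{2\ell}(z)$, $\ell\ge3$, there is a free flow $u_*$ in $B_\ell(z)$ such that $\|\nabla(u-u_*)\|_{z,\ell}\lesssim\|g\|_{z,2\ell}$.
\item In the setting of~(i), let $\sigma^\sharp$ be obtained by replacing $\sigma$, in each isolated particle, by its orthogonal projection onto $\nabla H^1(B(x))^d$. Then $\Div\sigma^\sharp=0$, $\int_{B(x)}\sigma^\sharp=\int_{B(x)}\sigma$, and $\|\dev\sigma^\sharp\|_{z,\ell}\lesssim\|(\nabla u,g)\|_{z,\ell+3}$ for all $z$ and $\ell\ge1$.
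\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ be isolated, with $B(x)$ meeting $B_\ell(z)$ in case~(ii). Let $w_x$ be divergence-free with $\int_{B(x)}2\nu\D(w_x):\D(\varphi)=\int_{B(x)}\sigma:\D(\varphi)$ for all divergence-free $\varphi\in H^1(B(x))^d$. Then $u_x:=u-\vartheta_xw_x$ satisfies, for the same $\varphi$,
\[\int_{B(x)}2\nu\D(u_x):\D(\varphi)=\int_{B(x)}\nu g:\D(\varphi),\qquad2\Div u_x=\Tr g.\]
Testing with $u_x$ minus a field of the same divergence and of size $C\|g\|_{\Ld^2(B(x))}$ in $H^1$, we get $\|\!\D(u_x)\|_{\Ld^2(B(x))}\lesssim\|g\|_{\Ld^2(B(x))}$. By Korn's inequality, after removing a rigid motion, $u_x$ extends to $H^1_0(B^+(x))^d$ with the same bound. Let $u_0$ be the sum of these extensions. Let $u_1$ be constant in the isolated particles, with $\Div u_1=\Div(u-u_0)$, the latter being multiplied by $\one_{B_\ell(z)}$ in case~(ii).

The field $u_2:=u-u_0-u_1$ is admissible and $\D(u_2)=\vartheta_x\D(w_x)$ in $B(x)$. Using $\int\sigma:\nabla\varphi=0$, we find for admissible test functions $\varphi$,
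\[\int2\mu_\Pc\D(u_2):\D(\varphi)=\int h:\nabla\varphi,\qquad\text{with}\quad|h|\lesssim|g|+|\nabla u_0|+|\nabla u_1|.\]
Choosing $\varphi=u_2$ gives~(i). For~(ii), subtract from $u_2$ the admissible solution in $H^1_0(B_\ell(z))^d$ of the same equation.

In~(iii), the first two properties follow from the definition. Extending test functions from $B(x)$ to $B^+(x)$ shows that $\|\sigma^\sharp+s\Id\|_{\Ld^2(B(x))}\lesssim\|\sigma+s\Id\|_{\Ld^2(B^\circ(x))}$ for all $s\in\R$. It remains to apply~\eqref{eq:pressure} in $B^\circ(x)$ and to note that $|\dev\sigma|\lesssim|\nabla u|+|g|$ outside the isolated particles.
\end{proof}

\begin{lem}[Meyers estimate]\label{lem:meyers}
There is $p>2$ such that, if $u$ is a free flow in $B_{C\ell}(z)$ with $\ell\ge1$, then its stress can be normalized so that $(\fint_{B_\ell(z)}[(\nabla u,\sigma)]_2^p)^{1/p}\lesssim\|\nabla u\|_{z,C\ell}$.
\end{lem}

\begin{proof}
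We argue as in~\cite[Section~3.3]{DG21}. Let $r\ge3$, let $\eta$ be a cut-off for $B_r(y)$ in $B_{2r}(y)$, and let $w=u-\fint_{B_{2r}(y)}u$. Test $\Div\sigma=0$ with $\eta^2w$. Using $\sigma:\nabla u\ge2|\!\D(u)|^2$, Korn's inequality for $\eta w$, and Lemma~\ref{lem:stress}(i), we get for all $\theta\in(0,1)$,
\[\|\nabla u\|_{y,r}\le\theta\|\nabla u\|_{y,3r}+C_\theta r^{-1}\|w\|_{y,2r}.\]
Consider the function that equals, on each unit lattice cube, the $\Ld^2$ norm of $\nabla u$ on that cube. By the above and the Poincar\'e--Sobolev inequality, it satisfies a reverse H\"older inequality with exponents $(2,\frac{2d}{d+2})$, up to a term with a small factor. On balls of bounded radius this is automatic. Gehring's lemma in the form~\cite[Proposition~5.1]{GM79} gives the bound on $[\nabla u]_2$, hence on $[\dev\sigma]_2$ by~\eqref{eq:inside}. Finally, \eqref{eq:pressure} on unit balls gives $[\sigma]_2\lesssim|\chi*\sigma|+[\dev\sigma]_2$, and we apply~\eqref{eq:pressure} in $\Ld^p(B_\ell(z))$ to $\chi*\sigma$.
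\end{proof}

\subsection{Transfer of large-scale regularity}
Let $\Pc',\Pc$ be two configurations, and let $S$ be an orientation-preserving homeomorphism of $\R^d$ such that $S$ and $S^{-1}$ are $2$-Lipschitz. We set
\[e_S:=|\nabla S-\Id|+|\kappa_\Pc\circ S-\kappa_{\Pc'}|.\]
For $G'=(\nabla u',\sigma')$, define $S_*G'=(\nabla\tilde u,\tilde\sigma)$ by $\tilde u\circ S=u'$ and by the Piola transform $\tilde\sigma\circ S=\sigma'(\nabla S)^T/\det\nabla S$. Then
\begin{equation}\label{eq:push}
\int\tilde\sigma:\nabla\varphi=\int\sigma':\nabla(\varphi\circ S),\qquad|\Rc_\Pc S_*G'|\circ S\lesssim|\Rc_{\Pc'}G'|+e_S|G'|.
\end{equation}
In particular, $\tilde\sigma$ is divergence-free if $\sigma'$ is.

\begin{lem}[Almost Lipschitz estimate]\label{lem:decay}
Given $C_0$, there is $\eta_0>0$ with the following property. Let $1\le R\le L$ and $a\in\R^d$. Assume that
\begin{equation}\label{eq:lip}
\|\nabla w\|_{a,\ell}\le C_0\|\nabla w\|_{a,\ell'}\quad\text{for $R\le\ell\le\ell'\le\tfrac L4$ and $w$ a free flow for $\Pc'$ in $B_{\ell'}(a)$,}
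\end{equation}
and that $\fint_{B_\ell(a)}\|e_S\|_{\Ld^\infty(B(x))}\,dx\le\eta_0$ for $R\le\ell\le L$. If $\Pc,u,\sigma$ are $FL\Z^d$-periodic and $\Div\sigma=0$, then, with $z=S(a)$ and $g=\Rc_\Pc(\nabla u,\sigma)$,
\begin{equation}\label{eq:decay}
\|\nabla u\|_{z,\ell}\lesssim_{C_0}\sup_{\ell\le\ell'\le dL}(\ell'/\ell)^\frac1{100}\|g\|_{z,\ell'}\qquad\text{for all $R\le\ell\le dL$.}
\end{equation}
\end{lem}

\begin{proof}
Let $\theta>0$ be small and $R/\theta\le\ell\le L$. By Lemma~\ref{lem:res}(ii), there is a free flow $u_*$ for $\Pc$ in $B_{\ell/2}(z)$ with $\|\nabla(u-u_*)\|_{z,\ell/2}\lesssim\|g\|_{z,\ell}$. Push $u_*$ and its stress forward by $S^{-1}$. By~\eqref{eq:push}, H\"older's inequality, and Lemma~\ref{lem:meyers}, the residual of the resulting pair for $\Pc'$ has quadratic mean at most $C\eta_0^s\|\nabla u_*\|_{z,\ell/2}$ on $B_{c\ell}(a)$, for some $s,c>0$. Applying Lemma~\ref{lem:res}(ii) for $\Pc'$, and then~\eqref{eq:lip}, we obtain
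\[\|\nabla u\|_{z,\theta\ell}\le C\big(1+\theta^{-\frac d2}\eta_0^s\big)\|\nabla u\|_{z,\ell}+C_\theta\|g\|_{z,\ell},\]
where $C$ depends on $C_0$ but not on $\theta$. Choose $\theta$, then $\eta_0$, so that the first prefactor is at most $\theta^{-1/200}$. We iterate up to a radius comparable to $L$, where Lemma~\ref{lem:res}(i) applies, and we sum the geometric series.
\end{proof}

\section{Weak--strong stability}\label{sec:stab}

We now compare two evolutions, using bounds on the gradient of only one of them. Everything here is deterministic.

\subsection{Defect functions}
We say that $\xi\ge0$ is \emph{tempered} if
\[\xi(x)\le(1+|x-y|)^d\xi(y)\qquad\text{for all $x,y$.}\]
Sums and minima of tempered functions are tempered, and so are constants and maximal functions $\Mc h$. Let $c_0\in(0,\frac1{10})$ be the constant fixed in Lemma~\ref{lem:straight} below. Consider configurations $\Pc,\Pc'$ that are periodic for $\Gamma=FN\Z^d$ and $\Gamma'=F'N\Z^d$, where $|F-\Id|,|F'-\Id|\le c_0$. We take $T_0$ so small that this holds along any history. A map $\Theta$ is \emph{equivariant} if $\Theta-F(F')^{-1}x$ is $\Gamma'$-periodic.

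\begin{defin}
Let $\Theta=\id+b$ be an equivariant homeomorphism of $\R^d$. A \emph{defect function} for $(\Theta,\Pc',\Pc)$ is a tempered $\Gamma'$-periodic function $\xi:\R^d\to[0,1]$ such that, for all $x,y\in\{\xi<1\}$,
\begin{gather}
|b(x)-b(y)|\le c_0\big(\xi(x)+\xi(y)\big)(1+|x-y|),\label{eq:D1}\\
x\in\Pc'\iff\Theta(x)\in\Pc.\label{eq:D2}
\end{gather}
\end{defin}

Nothing is required on $\{\xi=1\}$. The next lemma replaces $\Theta$ by a bi-Lipschitz map.

\begin{lem}[Straightening]\label{lem:straight}
For $c_0$ small enough, each defect function $\xi$ gives rise to an equivariant map $S$ such that
\[|\nabla S-\Id|\le\tfrac14,\qquad e_S\lesssim\xi,\qquad|S-\Theta|\le\xi\quad\text{on $\{\xi<1\}$}.\]
Moreover, there is $c_1>0$ such that if $x\in\Pc'$, $\gap(x)\ge\frac52\delta$, and $\xi(x)\le c_1$, then $\Theta(x)$ is a rigid particle of $\Pc$.
\end{lem}

\begin{proof}
We first construct $S$ and then compare the viscosities.

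\step1 Construction of $S$.\\
Let $\hat b:=b$ on $\{\xi<1\}$, and elsewhere let
\[\hat b_i(x):=\inf_{y:\,\xi(y)<1}\big(b_i(y)+2c_0|x-y|\big).\]
If $\xi\equiv1$, take $\hat b(x)=F(F')^{-1}x-x$ instead. By~\eqref{eq:D1}, this infimum defines a $2c_0$-Lipschitz function on $\R^d$ that is within $2c_0$ of $b_i$ on $\{\xi<1\}$. Hence $\hat b$ satisfies~\eqref{eq:D1} for all $x,y\in\R^d$, with $Cc_0$ in place of $c_0$. Choose $\eta\in C_c^\infty(B_{1+\delta/4})$ with $\eta=1$ on $B$, and set
\[S:=\id+\chi*\hat b+\sum_{x\in\Pc'\text{ isolated}}\eta(\cdot-x)\big(\hat b(x)-\chi*\hat b\big).\]
This map is equivariant. As $\xi$ is tempered, $|\nabla S-\Id|+|S-\id-\hat b|\le Cc_0\xi$ with $C$ independent of $c_0$. We fix $c_0$ so that $Cc_0\le\frac14$.

\step2 Proof that $|\kappa_\Pc(S(y))-\kappa_{\Pc'}(y)|\lesssim\xi(y)$.\\
We may assume $\xi(y)\le c_1$, with $c_1$ so small that, on the closure of $B_{10}(y)$, we have $\xi<1$ and $|b-b(y)|\le C\xi(y)\le\frac\delta{10}$. By Brouwer's theorem, $\Theta(B_{10}(y))\supset B_9(\Theta(y))$. In view of~\eqref{eq:D2}, the configuration $\Pc$ near $\Theta(y)$ is thus obtained from $\Pc'$ near $y$ by the translation $b(y)$, followed by displacements of size at most $C\xi(y)\le\frac\delta{10}$. This proves the last assertion of the lemma. It also shows that the values of $\nu$ at $y$ and $S(y)$, as well as $\vartheta_x$ and $\vartheta_{\Theta(x)}$ for $x\in\Pc'\cap B_3(y)$, differ by $O(\xi(y))$.

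If such an $x$ is isolated, then $S$ maps $B(x)$ onto $B(\Theta(x))$. If it is not, then $\vartheta_x=\vartheta_{\Theta(x)}=1$. The claim now follows from~\eqref{eq:kappa}.
\end{proof}

\begin{rem}[Well-posedness of the dynamics]\label{rem:wp}
Fix a periodic configuration, and perturb its points and its lattice by at most $s\ll1$. Then there is a homeomorphism $\Theta$ that realizes this perturbation and has a constant defect function $\xi=O(s)$. By~\eqref{eq:push} and Lemmas~\ref{lem:res}(i) and~\ref{lem:straight}, the solution of~\eqref{eq:steady} changes by $O(s)$ in $\Ld^2_{\rm loc}$. The particles therefore obey a finite system of ODEs that is locally Lipschitz as long as centers are distinct. Centers never merge, since $|\nabla\chi*u_t|\lesssim N^{d/2}$ by Lemma~\ref{lem:stress}. So~\eqref{eq:dyn} has a unique solution on $[0,T_0]$, it is measurable in $\omega$, and $t\mapsto u_t\in\Ld^2_{\rm loc}$ is continuous wherever $E$ is.
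\end{rem}

\subsection{Propagation of defects}
By a \emph{motion} of size $N$ with history $E$, we mean a family $(u_t,\Pc_t)$ with the following properties. The field $u_t$ is divergence-free, $u_t-E(t)x$ is $\Gamma_t$-periodic with zero mean, $\sup_t\|\nabla u_t\|<\infty$, and $v:=\chi*u$ is continuous in $(t,x)$ apart from finitely many times. The set $\Pc_t$ is the image of an $N\Z^d$-periodic configuration under the flow $\Phi_t$ of $v$. This flow preserves volume. No equation is imposed on $u$.

For a periodic field $G$ we set
\[\Lambda[G]:=\Mc\big([G]_2^{2d}\big)^\frac1{2d}.\]
This function is tempered and $\|G\|_{x,\ell}\lesssim\Lambda[G](x)$ for all $\ell\ge1$. If $|\nabla u|\le|G|$, Morrey's inequality gives
\begin{equation}\label{eq:morrey}
|v(x)-v(y)|\lesssim\Lambda[G](x)\,(1+|x-y|).
\end{equation}
Consider two motions of the same size, the second one being denoted with primes. A \emph{defect function at time $t$} is one for $(\Theta_t,\Pc'_t,\Pc_t)$, where $\Theta_t:=\Phi_t\circ(\Phi_t')^{-1}$. For fixed $t$ we write $x_h:=\Phi'_{t+h}\circ(\Phi_t')^{-1}(x)$.

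\begin{lem}\label{lem:prop}
Let $t$ be a continuity time of $v$ and $v'$, and let $\Lambda=\Lambda[G']$ for some periodic $G'\in\Ld^2_{\rm loc}$ with $|G'|\ge|\nabla u_t'|$. Let $\xi$ be a defect function at time $t$, let $S$ be its straightening, and let $W:=|\nabla(u_t\circ S-u'_t)|$. As $h\downarrow0$, there are defect functions $\xi_h$ at time $t+h$ with
\[\xi_h(x_h)\le\xi(x)+Ch\,\Mc(\Lambda\xi+W)(x)+o(h),\]
where $o(h)$ is uniform in $x$ and $\xi$. For arbitrary $t$, and $h$ of either sign, one can achieve $\xi_h(x_h)\le\xi(x)+C'|h|$, where $C'$ depends only on the two motions.
\end{lem}

\begin{proof}
Set $H:=\Mc(\Lambda\xi+W)$. This function is tempered, it is bounded independently of $\xi$, and $\Lambda\xi\lesssim H$.

\step1 Proof that $V:=v\circ\Theta_t-v'$ satisfies, for $x,y\in\{\xi<1\}$,
\begin{equation}\label{eq:V}
|V(x)-V(y)|\lesssim\big(H(x)+H(y)\big)(1+|x-y|).
\end{equation}
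Let $U:=u_t\circ S-u_t'$ and $\chi^x:=\chi(S-\Theta_t(x))\det\nabla S$. By Lemma~\ref{lem:straight}, $\chi^x$ is a probability density supported in $B_3(x)$ and $|\chi^x-\chi(\cdot-x)|\lesssim\xi(x)$. A change of variables gives
\[V(x)=\int\chi^xU+\int\big(\chi^x-\chi(\cdot-x)\big)u'_t.\]
By Poincar\'e's inequality, the last term is $O(\Lambda(x)\xi(x))$. The same inequality, applied on dyadic balls around $x$ and around $y$, bounds $|\int\chi^xU-\int\chi^yU|$ by $C(\Mc W(x)+\Mc W(y))(1+|x-y|)$. This proves~\eqref{eq:V}.

\step2 Construction of $\xi_h$.\\
Write $b_t=\Theta_t-\id$. Both flows are sums of a linear and of a periodic map, so that, uniformly in $x,y$,
\[b_{t+h}(x_h)-b_{t+h}(y_h)=b_t(x)-b_t(y)+h\big(V(x)-V(y)\big)+o(h)(1+|x-y|).\]
Likewise, by~\eqref{eq:morrey},
\begin{equation}\label{eq:stretch}
1+|x-y|\le\big(1+Ch\,(\Lambda(x)\wedge\Lambda(y))+o(h)\big)(1+|x_h-y_h|).
\end{equation}
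Hence, if $\xi(x),\xi(y)<1$, inequality~\eqref{eq:D1} holds at time $t+h$ at the points $x_h,y_h$, with the values at $x,y$ of the tempered function $\tilde\xi:=\xi+ChH+o(h)$. Here $o(h)$ is a nonnegative constant. Define
\[\xi_h(x_h):=1\wedge\sup_y\,(1+|x_h-y_h|)^{-d}\,\tilde\xi(y).\]
This function is tempered and periodic. If $\xi_h(x_h)<1$, then $\xi(x)\le\tilde\xi(x)\le\xi_h(x_h)<1$. As~\eqref{eq:D2} is preserved along trajectories, $\xi_h$ is a defect function. By~\eqref{eq:stretch} and since $\tilde\xi$ is tempered,
\[\xi_h(x_h)\le\big(1+Ch\Lambda(x)+o(h)\big)^d\,\tilde\xi(x),\]
which is the desired bound. The last assertion follows from the same construction, using only that $v$ and $v'$ are Lipschitz.
\end{proof}

\subsection{The stability estimate}

\begin{prop}\label{prop:stab}
Let $(u_t,\Pc_t)$ solve~\eqref{eq:dyn} with data $(E,f)$ of size $N$, let $\sigma_t$ be its stress, and let $G=(\nabla u,\sigma)$. Let $(u'_t,\Pc'_t)$ be a motion of size $N$ with history $E'$, where $E'=0$ if $f\ne0$, and assume $\int_0^{T_0}\|\nabla u'_t\|\,dt\le1$. Let $\sigma'_t$ be periodic with $-\Div\sigma_t'=f(t)$, and let $G'=(\nabla u',\sigma')$, $\Lambda=\Lambda[G']$. Denote by $\mathfrak d(t)$ the infimum of $\|\xi\|$ over all defect functions at time $t$. For $A\ge1$ set
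\[r(t):=\|\Rc_{\Pc'_t}G'_t\|+\|\Lambda_t\one_{\Lambda_t>A}\|+|E(t)-E'(t)|,\qquad\Ec(t):=A\,\mathfrak d(t)+r(t).\]
Then the following hold at every time $t\le T_0$.
\begin{enumerate}[(i)]
\item $\mathfrak d(t)\le e^{CAt}\mathfrak d(0)+C\int_0^te^{CA(t-s)}r(s)\,ds$.
\item If $E=E'$, then $\fint|u-u'|\lesssim N\Ec$.
\item If $f=0$, then $|\dev(\fint\sigma-\fint\sigma')|\lesssim\Ec$.
\item If $f=0$ and $E=E'$, then $|\fint{\rm e}_k(G-G')|\lesssim|k|(\Ec+\frac AN)$ for all $k\in\Z^d\setminus\{0\}$, where ${\rm e}_k(x):=\exp(\frac{2\pi i}Nk\cdot F_t^{-1}x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a defect function $\xi$ at time $t$, let $S$ and $W$ be as above, and write $S_*G'=(\nabla\tilde u,\tilde\sigma)$ and $\Ec_\xi:=A\|\xi\|+r(t)$. We have
\[\|G\|\lesssim1,\qquad\|G'\|\lesssim A+r,\qquad\|\xi G'\|\lesssim\|\xi\Lambda\|\le\Ec_\xi.\]
We prove $\|W\|\lesssim\Ec_\xi$, as well as (ii)--(iv) with $\Ec_\xi$ in place of $\Ec$. These are trivial if $\|\xi\|>\frac12$, so we assume $\|\xi\|\le\frac12$.

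\step1 Proof that $\|S-\id\|\lesssim N\|\xi\|$ if $E=E'$.\\
Since the flows preserve volume and the periodic parts of the velocities have zero mean, $\Theta_t-\id$ has zero mean. By Poincar\'e's inequality for the velocities, $\|\Theta_t-\id\|\lesssim N$. The set $\{\xi=1\}$ has relative volume at most $\|\xi\|^2$, hence
\[\Big|\fint(S-\id)\Big|\le\fint|S-\Theta_t|\le\|\xi\|\big(1+\|S-\id\|+CN\big).\]
The claim follows from Poincar\'e's inequality for $S-\id$ and from $\|\xi\|\le\frac12$.

\step2 Proof that $\|W\|\lesssim\Ec_\xi$.\\
The field $u-\tilde u-Mx$ is $\Gamma_t$-periodic, where $M:=E(t)-E'(t)F'_tF_t^{-1}$. As $F_t(F'_t)^{-1}=\fint\nabla S$, we have $|M|\lesssim\Ec_\xi$. For periodic $\varphi$, \eqref{eq:push} gives
\[\Big|\fint(\sigma-\tilde\sigma):\nabla\varphi\Big|=\Big|\fint f\cdot(\varphi-\varphi\circ S)\Big|\lesssim\|\xi\|\|\nabla\varphi\|.\]
Here, if $f\ne0$, we used $|f|\le\frac1N$, Step~1, and the inequality
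\begin{equation}\label{eq:compos}
\fint|\varphi-\varphi\circ S|\lesssim\|S-\id\|\,\|\nabla\varphi\|,
\end{equation}
which holds because the maps $\id+s(S-\id)$, $0\le s\le1$, are uniformly bi-Lipschitz. So there is a periodic $h$ with $\|h\|\lesssim\|\xi\|$, and with $h=0$ if $f=0$, such that $\sigma-\tilde\sigma-h$ is divergence-free. By~\eqref{eq:push}, the pair $(\nabla(u-\tilde u)-M,\sigma-\tilde\sigma-h)$ has a residual of norm $O(\Ec_\xi)$. Lemma~\ref{lem:res} then gives $\|W\|\lesssim\Ec_\xi$, and also $\|\dev(\sigma-\tilde\sigma)^\sharp\|\lesssim\Ec_\xi$ if $f=0$.

\step3 Conclusion.\\
By Lemma~\ref{lem:prop} and the maximal inequality, $\mathfrak d$ is Lipschitz and $\mathfrak d(t+h)\le\|\xi\|+Ch\,\Ec_\xi+o(h)$ at continuity times. Minimizing over $\xi$ gives $\dot{\mathfrak d}\lesssim A\mathfrak d+r$ almost everywhere, hence~(i).

For~(ii), Poincar\'e's inequality shows that $u-\tilde u$ is within $CN\Ec_\xi$ of a constant, while $\fint|\tilde u-u'|\lesssim N\Ec_\xi$ by~\eqref{eq:compos} and Step~1. We conclude because $u-u'$ has zero mean.

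Item~(iii) follows from $\fint(\sigma-\tilde\sigma)=\fint(\sigma-\tilde\sigma)^\sharp$ and $\fint\tilde\sigma=\fint\sigma'(\nabla S)^T$.

In~(iv), the bound for the velocity gradients follows from~(ii). The operation $\sharp$ preserves integrals over particles, so it changes $\fint{\rm e}_k(\sigma-\tilde\sigma)$ by $O(\frac{|k|}N(A+r))$. By Step~1, $\fint{\rm e}_k\tilde\sigma=\fint({\rm e}_k\circ S)\sigma'(\nabla S)^T$ differs from $\fint{\rm e}_k\sigma'$ by $O(|k|\Ec_\xi)$. This proves the bound for $\dev(\sigma-\sigma')$. As $\sigma-\sigma'$ is divergence-free, each of its nonzero Fourier modes is controlled by the deviatoric part of that mode.
\end{proof}

\section{Corrector estimates}\label{sec:cor}

We turn to the cell dynamics, with a fixed history and a fixed size $L$. Let $\Gb_t$ be the collection of the $G_{t,E_0}$ as $E_0$ runs over an orthonormal basis of $\Md_0$, and set
\[\Lambda_t:=\Lambda[\Gb_t],\qquad h_t:=\int_0^t\Lambda_s\circ\Phi_s\,ds,\qquad K(t):=\sup_{q\ge2}q^{-\frac23}\Big(\E\fint[\Gb_t]_2^q\Big)^\frac1q.\]
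By Lemma~\ref{lem:stress} we have $\|\Gb_t\|\simeq1$, hence $1\lesssim K(t)\lesssim L^{d/2}$. The maximal inequality yields
\begin{equation}\label{eq:Lambda}
\Big(\E\fint\Lambda_t^q\Big)^\frac1q\lesssim K(t)\,q^\frac23\qquad\text{for all $q\ge1$.}
\end{equation}
Theorem~\ref{th:cor} rests on the following self-improving estimate, which is proved in Section~\ref{sec:self}.

\begin{prop}\label{prop:self}
There is a constant $\tau_0>0$ such that $\int_0^{t_0}K\le\tau_0$ implies $K(t_0)\lesssim K(t_0)^{1/2}$.
\end{prop}

We also need a measure of the distortion of the flow. Let
\[\lambda_t(x):=\sup_y\frac{|\Phi_t(x)-\Phi_t(y)-(x-y)|}{1+|x-y|}.\]
The triangle inequality, and~\eqref{eq:morrey} together with Gr\"onwall's lemma, give
\begin{equation}\label{eq:lambda}
\lambda_t(x)\le2(1+|x-y|)\lambda_t(y),\qquad\lambda_t\le e^{Ch_t}-1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:cor}]
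The function $t\mapsto\int_0^tK$ is continuous. As long as it is at most $\tau_0$, Proposition~\ref{prop:self} gives $K\le C$, so that it is at most $Ct$. Hence $K\le C$ on $[0,T_0]$ if $T_0\le\tau_0/(2C)$, which proves~\eqref{eq:moments}.

Suppose that the gap of the particle starting at $x$ is below $\frac52\delta$ at some time $s\le t$. Initial gaps are at least $3\delta$, so $\lambda_s(x)\gtrsim1$, and~\eqref{eq:lambda} implies $h_t\ge c$ on $B(x)$. These balls are disjoint. By~\eqref{eq:Lambda} and since the flow preserves volume, the expected relative volume of $\{h_t\ge c\}$ is at most $(Ctq^{2/3})^q$ for every $q\ge1$. It remains to optimize in $q$.
\end{proof}

We record a consequence: for all $t\le T_0$ and $A\ge1$,
\begin{equation}\label{eq:tail}
\E\,\|\Lambda_t\one_{\Lambda_t>A}\|\lesssim\exp(-\tfrac1CA^\frac32).
\end{equation}

\subsection{Probabilistic tools}
The cell dynamics is a function of $(\omega_n)_{n\in Q_L}$. For two such families, let $J(\omega,\omega'):=\{n\in Q_L\cap\Z^d:\omega_n\ne\omega_n'\}$. We use concentration for weighted Hamming distances, which is contained in~\cite[Theorem~4.1.1]{Talagrand}: for any event $\Ac$, any weights $\alpha_n\ge0$, and $s>0$,
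\begin{equation}\label{eq:conc}
\Pm[\Ac]\;\Pm\bigg[\inf_{\omega'\in\Ac}\sum_{n\in J(\omega,\omega')}\alpha_n>s\Big(\sum_n\alpha_n^2\Big)^\frac12\bigg]\le e^{-s^2/4}.
\end{equation}
When we compare the evolutions starting from $\omega$ and $\omega'$, we have $\Theta_0=\id$. By the finite range assumption, a defect function at time $0$ is therefore
\begin{equation}\label{eq:xi0}
\xi_J:=1\wedge C\big(1+\dist(\cdot,J+L\Z^d)\big)^{-d}.
\end{equation}

Shifting the periodic extension of $\omega$ by $n\in\Z^d$ translates the solution at time $t$ by $F_tn$. Let $Y_t$ be the flow of $\chi_R*u$, where $\chi_R=R^{-d}\chi(\cdot/R)$ and $R\ge1$, and let $\Psi\ge0$ be a periodic field that is translated along with $\Gb_t$. Then the law of $\Psi(Y_t(a))$ is $\Z^d$-periodic in $a$. As $Y_t$ preserves volume, we get
\begin{equation}\label{eq:stat}
\int_{[0,1)^d}\E\,\Psi(Y_t(a))\,da=\E\fint\Psi.
\end{equation}
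For $R=1$ we have $Y_t=\Phi_t$.

Finally, we use the following result of Duerinckx and Gloria~\cite[Theorems~3 and~5.3]{DG21}. \emph{For a stationary ergodic ensemble of rigid unit balls with gaps at least $3\delta$, there are a constant $C$ and an almost surely finite random radius $r_*$ such that every free flow $w$ in $B_{\ell'}(0)$ satisfies $\|\nabla w\|_{0,\ell}\le C\|\nabla w\|_{0,\ell'}$ for $r_*\le\ell\le\ell'$.} It applies to $\Pc(\omega)-a$, with $a$ uniformly distributed in $[0,1)^d$.

\subsection{Proof of Proposition~\ref{prop:self}}\label{sec:self}
Write $\tau:=\int_0^{t_0}K\le\tau_0$ and $K_0:=K(t_0)$. We fix $R$ with $R_1\le R\le L$. The constants $\tau_0$ and $R_1$ are chosen along the way, independently of $K_0$. The argument has five steps.

\step1 The typical set.\\
For $a\in[0,1)^d$ define
\[m(t):=\sup_{x\in\R^d}\frac{\Lambda_t(\Phi_t(a)+x)}{\log(2+|x|)}.\]
We claim that $a$ can be chosen such that the following properties hold on an event $\Ac$ with $\Pm[\Ac]\ge\frac12$:
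\begin{enumerate}[\quad(a)]
\item $m(t_0)\lesssim K_0$ and $\int_0^{t_0}m\lesssim\tau$;
\item $\Mc(|\Gb_{t_0}|^2)(\Phi_{t_0}(a))\lesssim1$;
\item $\Mc h_{t_0}(a)\lesssim\tau$;
\item the configuration $\Pc^L$ satisfies~\eqref{eq:lip} at the point $a$, with $C_0\lesssim1$.
\end{enumerate}
By Fubini's theorem, it suffices that each fails with probability at most $\frac18$ when $a$ is uniformly distributed. As $\Lambda_t$ is tempered, the supremum defining $m$ can be restricted to $\Z^d$ up to a constant factor. Then~\eqref{eq:Lambda}, \eqref{eq:stat}, and a union bound give $\int\E\,m(t)\,da\lesssim K(t)$, and Markov's inequality yields~(a). Items~(b) and~(c) follow from stationarity and the weak-type maximal inequality, since $\|\Gb_{t_0}\|\lesssim1$ and $\E\fint h_{t_0}\lesssim\tau$. Item~(d) follows from the result just quoted if $R_1$ is large, since $\Pc^L=\Pc(\omega)$ in $B_{L/3}(0)$.

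Apply~\eqref{eq:conc} with $\alpha_n=(R+|n|)^{-3d/4}$, for which $(\sum\alpha_n^2)^{1/2}\lesssim R^{-d/4}$, and with $s=R^{3d/8}$. Outside an event of probability at most
\begin{equation}\label{eq:proba}
2\exp\big(-\tfrac14R^{3d/4}\big),
\end{equation}
there is $\omega'\in\Ac$ with $\sum_{n\in J(\omega,\omega')}\alpha_n\lesssim R^{d/8}$.

We fix such a pair $(\omega,\omega')$ and argue deterministically. Primes refer to $\omega'$. So do $\Lambda,h,\lambda,m$ for the rest of the proof, and we set $x_t':=\Phi'_t(a)$. With a large constant $C_2$, define
\[\varrho_t:=R+\dist(\cdot,x'_t+\Gamma_t),\qquad\beta(t):=\tfrac34d+C_2\int_0^tm,\qquad w_t:=\varrho_t^{-\beta(t)}.\]
By~(a), we have $\beta\le\frac{13}{16}d$ on $[0,t_0]$ if $\tau_0$ is small in terms of $C_2$. Integrals with these weights are taken over one period. As $w_0(x)\le w_0(n)(1+|x-n|)^{3d/4}$, the function~\eqref{eq:xi0} satisfies
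\begin{equation}\label{eq:init}
\int w_0\,\xi_J^2\le C\sum_{n\in J}\alpha_n\le C_1R^{d/8}.
\end{equation}

\step2 Regularity at time $t$.\\
Let $t\le t_0$ and let $\xi$ be a defect function at time $t$ such that
\begin{equation}\label{eq:small}
\int w_t\,\xi^2\le2C_1R^{d/8}.
\end{equation}
Let $S$ be its straightening. Since $\beta\le\frac{13}{16}d$, we have
\begin{equation}\label{eq:xidecay}
\|\xi\|_{x'_t,\ell}^2\lesssim R^{d/8}\ell^{-3d/16}\le\ell^{-d/16}\qquad\text{for $R\le\ell\lesssim L$.}
\end{equation}
Next we compare $\Pc'_t$ with $\Pc'_0$. By~\eqref{eq:lambda},
\[\xi^0(x):=1\wedge c_0^{-1}\sup_y\,(1+|x-y|)^{-d}\lambda_t(y)\]
is a defect function for $(\Phi'_t,\Pc_0',\Pc_t')$, and $\xi^0\lesssim h_{t_0}$. Let $S^0$ be its straightening. By~(a), $\xi^0(a)<1$, so $|S^0(a)-x'_t|\le1$.

The map $\Sigma:=S\circ S^0$ and its inverse are $2$-Lipschitz. With respect to the configurations $\Pc'_0$ and $\Pc_t$, it satisfies $e_\Sigma\lesssim\xi^0+\xi\circ S^0$. By~(c) and~\eqref{eq:xidecay},
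\[\fint_{B_\ell(a)}\|e_\Sigma\|_{\Ld^\infty(B(x))}\,dx\lesssim\tau+R^{-d/32}\qquad\text{for $R\le\ell\le L$.}\]
For $\tau_0$ small and $R_1$ large, Lemma~\ref{lem:decay} applies thanks to~(d). So~\eqref{eq:decay} holds for $\Pc_t$ around the point $z_t:=\Sigma(a)$, and $|z_t-S(x_t')|\le2$.

For $|E_0|\le1$, write $G_{t,E_0}-S_*G'_{t,E_0}=(\nabla\hat u,\hat\sigma)$. This pair has a periodic velocity and a divergence-free stress. By~\eqref{eq:push}, its residual $g$ satisfies $|g|\circ S\lesssim\xi|\Gb'_t|$. Hence, for $R\le\ell\le dL$,
\begin{equation}\label{eq:diff}
\|(\nabla\hat u,g)\|_{z_t,\ell}\lesssim\sup_{\ell\le\ell'\le dL}(\ell'/\ell)^\frac1{100}\|\xi\Gb_t'\|_{x'_t,2\ell'}.
\end{equation}

\step3 Proof that a defect function satisfying~\eqref{eq:small} exists at every time $t\le t_0$.\\
Let $\mathfrak D(t)$ be the infimum of $\int w_t\xi^2$ over defect functions at time $t$. It is Lipschitz by Lemma~\ref{lem:prop}. In view of~\eqref{eq:init}, it suffices to prove $\dot{\mathfrak D}\le0$ at almost every time such that $\mathfrak D(t)<2C_1R^{d/8}$.

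Let $\xi$ satisfy~\eqref{eq:small}, let $W$ be as in Lemma~\ref{lem:prop}, and set $H=\Mc(\Lambda_t\xi+W)$. For $\frac34d\le\beta\le\frac78d$ and periodic $\varphi$, the integral $\int\varrho_t^{-\beta}\varphi^2$ is comparable to the sum of $\ell^{d-\beta}\|\varphi\|_{x_t',\ell}^2$ over dyadic multiples $\ell$ of $R$ up to $CL$. We use~\eqref{eq:diff} with $E_0=E(t)$, for which $W\simeq|\nabla\hat u|\circ S$, and we sum over $\ell$. Since $d-\beta>\frac1{50}$, this gives $\int\varrho_t^{-\beta}W^2\lesssim\int\varrho_t^{-\beta}\Lambda_t^2\xi^2$. The weights $\varrho_t^{-\beta}$ belong uniformly to the Muckenhoupt class $A_1$ of the torus, so
\[\int\varrho_t^{-\beta}H^2\lesssim\int\varrho_t^{-\beta}\Lambda_t^2\xi^2.\]
Integrate this over $\beta\in[\beta(t),\beta(t)+\frac d{16}]$ and use $\Lambda_t\le m(t)\log\varrho_t$. We find
\[\int\frac{w_t}{\log\varrho_t}H^2\lesssim m(t)^2\int w_t\,\xi^2\log\varrho_t,\qquad\text{hence}\qquad\int w_t\,\xi H\lesssim m(t)\int w_t\,\xi^2\log\varrho_t.\]
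On the other hand, apply~\eqref{eq:morrey} at the points of $x'_t+\Gamma_t$, which are themselves trajectories. For almost every $t$, this gives
\[w_{t+h}(x_h)\le w_t(x)\Big(1+h\,m(t)\big(C-C_2\log\varrho_t(x)\big)+o(h)\Big).\]
Combining these bounds with Lemma~\ref{lem:prop}, and using that $x\mapsto x_h$ preserves volume,
\[\mathfrak D(t+h)\le\int w_t\,\xi^2+h\,m(t)(C-C_2)\int w_t\,\xi^2\log\varrho_t+o(h).\]
Here $C$ does not depend on $C_2$, and $o(h)$ does not depend on $\xi$. We choose $C_2=C$ and minimize over $\xi$.

\step4 Proof that for all $t\le t_0$,
\begin{equation}\label{eq:bounds}
\sup_{\ell\ge R}\|\nabla u_t\|_{z_t,\ell}\lesssim m(t),\qquad\sup_{\ell\ge R}\|\Gb_{t_0}\|_{z_{t_0},\ell}\lesssim K_0^\frac12,
\end{equation}
where $z_t$ is associated with a defect function given by Step~3.\\
By periodicity it suffices to consider $\ell\le dL$. By~\eqref{eq:xidecay} and since $d\ge2$,
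\[\|\xi\Gb_t'\|_{x_t',2\ell}\lesssim m(t)\,\ell^{-d/32}\log\ell\lesssim m(t)\,\ell^{-\frac1{20}}.\]
Together with~\eqref{eq:diff} and $\|\Gb'_t\|_{x'_t,2\ell}\lesssim\Lambda_t(x'_t)\le m(t)$, this proves the first bound.

At time $t_0$, property~(b) shows that the same quantity is also $O(1)$. Taking the geometric mean of the two bounds and using~(a), we get from~\eqref{eq:diff} and Lemma~\ref{lem:res}(iii)
\[\|(\nabla\hat u,\dev\hat\sigma^\sharp)\|_{z_{t_0},\ell}\lesssim K_0^\frac12\ell^{-\frac1{40}}.\]
By~\eqref{eq:pressure}, the means of $\Tr\hat\sigma^\sharp$ on two consecutive dyadic balls differ by at most this amount. At scale $L$ we have $\|\hat\sigma^\sharp\|\le\|\hat\sigma\|\lesssim1$. Summing over scales gives $\|\hat\sigma^\sharp\|_{z_{t_0},\ell}\lesssim K_0^{1/2}$. With~(b), this bounds the velocity gradients everywhere and the stresses outside the isolated particles. Estimate~\eqref{eq:inside} bounds the stresses inside them.

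\step5 Conclusion.\\
The point $z_t$ depends on $\omega'$, so we must relate it to a point that depends on $\omega$ only. Let $a'\in[0,1)^d$ and $y_t:=Y_t(a')$, where $Y$ is the flow of $\chi_R*u$. We claim that $|y_t-z_t|\le7R$ for all $t\le t_0$. Consider the Lipschitz function
\[\Delta(t):=\fint_{B_R(a)}R\wedge\big|\Phi_t(x)-y_t-(x-a')\big|\,dx,\qquad\Delta(0)=0.\]
Suppose $\Delta(t)\le\frac R4$. Then at least three quarters of the points $x\in B_R(a)$ satisfy $|\Phi_t(x)-y_t|\le3R$. By~\eqref{eq:lambda} and~(a) we have $\Phi_t'(B_R(a))\subset B_{2R}(x_t')$. Thus, by~\eqref{eq:xidecay}, at least three quarters of these points also satisfy $\xi(\Phi_t'(x))<1$. For the latter, $|\Phi_t(x)-S(\Phi'_t(x))|\le1$, hence $|\Phi_t(x)-z_t|\le4R$. Some $x$ has both properties, so $|y_t-z_t|\le7R$.

Since $\Phi_t$ preserves volume, Poincar\'e's inequality and~\eqref{eq:bounds} then give
\[\dot\Delta(t)\lesssim\fint_{B_{3R}(y_t)}\big|\chi*u_t-(\chi_R*u_t)(y_t)\big|\lesssim R\,\|\nabla u_t\|_{y_t,4R}\lesssim R\,m(t).\]
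By~(a), if $\tau_0$ is small, $\Delta$ never reaches $\frac R4$, and the claim follows.

By~\eqref{eq:bounds}, we conclude that $[\Gb_{t_0}]_2(Y_{t_0}(a'))\le CK_0^{1/2}R^{d/2}$ outside an event of probability~\eqref{eq:proba}. By~\eqref{eq:stat},
\[\E\fint\one_{[\Gb_{t_0}]_2>CK_0^{1/2}R^{d/2}}\le2\exp\big(-\tfrac14(R^{d/2})^{\frac32}\big)\]
for $R_1\le R\le L$. For $R>L$ the left-hand side vanishes because $\|\Gb_{t_0}\|\lesssim1$. Integrating this tail bound gives $K_0\lesssim K_0^{1/2}$.\qed

\subsection{Sublinearity of correctors}
Let $\psi:=u_t-E(t)x$, let $\sigma$ be the stress of $u_t$, and define the periodic potentials with zero mean
\[\Pi_{ik}:=\triangle^{-1}(\partial_k\psi_i-\partial_i\psi_k),\qquad\zeta_{ikl}:=\triangle^{-1}(\partial_l\sigma_{ik}-\partial_k\sigma_{il}).\]
They are skew-symmetric in their last two indices, and $\Div\Pi=\psi$, $\Div\zeta=\sigma-\fint\sigma$. Set
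\[\Xi(t):=\Big|\fint\sigma-\E\fint\sigma\Big|+\sup_{\R^d}\Big[\tfrac1{L^2}|\Pi|+\tfrac1L|\nabla\Pi|+\tfrac1L|\zeta|\Big]_2.\]

\begin{prop}\label{prop:sublin}
There is $\gamma_0\in(0,1]$ such that $\|\Xi(t)\|_{\Ld^{4d}(\Pm)}\lesssim L^{-\gamma_0}$ for all histories and all $t\le T_0$.
\end{prop}

\begin{proof}
Let $G=(\nabla u_t,\sigma)$, let $k\in\Z^d$, and let $X$ be a real component of $\hat G(k):=\fint{\rm e}_kG$. Note that $|X|\lesssim1$. Take $A=(\log L)^{3/4}$. By~\eqref{eq:tail}, the event
\[\|\Lambda_t\one_{\Lambda_t>A}\|+\int_0^t\|\Lambda_s\one_{\Lambda_s>A}\|\,ds\le\tfrac1L\]
has probability at least $\frac34$. Let $\Ac$ be its intersection with the event that $X$ is at most its median.

Apply~\eqref{eq:conc} with $\alpha_n=1$ and $s=L^{d/4}$. Outside an event of probability $4\exp(-\frac14L^{d/2})$, there is $\omega'\in\Ac$ with $\sharp J\le L^{3d/4}$. Then $\mathfrak d(0)\lesssim L^{-d/8}\le L^{-1/4}$ by~\eqref{eq:xi0}. Proposition~\ref{prop:stab} gives $\Ec(t)\lesssim Ae^{CA}L^{-1/4}$, and shows that $X(\omega)$ exceeds the median by at most $C(1+|k|)L^{-1/5}$. The same applies to $-X$, so
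\[\|\hat G(k)-\E\hat G(k)\|_{\Ld^{4d}(\Pm)}\lesssim(1+|k|)L^{-\frac15}.\]
By stationarity, $\E\hat G(k)=0$ for $k\notin L\Z^d$.

After rescaling to unit period, $L^{-2}\Pi$, $L^{-1}\nabla\Pi$, and $L^{-1}\zeta$ are obtained from $G$ by smooth homogeneous Fourier multipliers of degree $-1$ or $-2$. The part of their kernels at frequency $2^j$ has norm $O(2^{-j/2})$ in $\Ld^{2d/(2d-1)}$. Hence, for $1\le M<\frac L2$,
\[\Xi(t)\lesssim\sum_{|k|\le2M}|\hat G(k)-\E\hat G(k)|+M^{-\frac12}\Big(\fint[G]_2^{2d}\Big)^\frac1{2d}.\]
By Theorem~\ref{th:cor}, the norm of the right-hand side is $O(M^{d+1}L^{-1/5}+M^{-1/2})$. We take for $M$ a small power of $L$.
\end{proof}

\section{Quantitative homogenization}\label{sec:hom}

Theorems~\ref{th:law} and~\ref{th:hom} both follow by comparing the dynamics of size $N$ with a patchwork of cell dynamics of size $L\le\sqrt N$.

\subsection{Two-scale expansion}
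Let $N\ge L^2$ and let $(E,f)$ be data of size $N$. Let $\bar u$ be a deterministic divergence-free field such that $\bar u-E(t)x$ is $\Gamma_t$-periodic with zero mean, $\bar u$ and $\nabla\bar u$ are continuous apart from finitely many times, and
\begin{equation}\label{eq:ubar}
|\nabla\bar u|\le1,\qquad|\nabla\bar u(t,x)-\nabla\bar u(t,y)|\le\big(\tfrac1N|x-y|\big)^\frac12.
\end{equation}
Let $\bar\sigma$ be symmetric and periodic, with $|\bar\sigma|\lesssim1$ and $-\Div\bar\sigma=f$. Denote by $\bar\Phi$ the flow of $\bar u$, put $E^a(t):=\nabla\bar u(t,\bar\Phi_t(a))$, and define the consistency error
\[\mathfrak e:=\sup_{t,a}\,\sup_{|y|\le dL}\big|\dev\bar\sigma(t,\bar\Phi_t(a)+y)-2\,\E\BB_{L,t}[E^a]\,E^a(t)^\Sym\big|.\]

\begin{prop}\label{prop:patch}
There are a random motion $(u',\Pc')$ with history $E$ and with $\Pc_0'=\Pc^N$, and a periodic $\sigma'$ with $-\Div\sigma'=f$, such that the following holds. With the notation of Proposition~\ref{prop:stab} and $A=(\log L)^{3/4}$, for all $t\le T_0$,
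\[\E\,r(t)\lesssim L^{-\gamma}+\mathfrak e,\qquad\E\,\|u'_t-\bar u(t)\|\lesssim L,\qquad\Pm\Big[\int_0^{T_0}\|\nabla u'_s\|\,ds>1\Big]\lesssim L^{-\gamma}.\]
The expected number per period of particles of $\Pc_t'$ with gap below $\frac52\delta$ is at most $CN^d(L^{-\gamma}+\exp(-\frac1Ct^{-3/2}))$.
\end{prop}

\begin{proof}
Set $\rho:=L^{-\gamma_0/4}$. We construct the motion, identify its particles, and estimate the errors.

\step1 Construction.\\
Let $\{a_j\}_j$ be the points of $L\Z^d$ with $a_j+Q_L\subset Q_N$. Consider the cell dynamics associated with $\omega_{\cdot+a_j}$ and with the history $E_j:=E^{a_j}$, and denote its objects by $u_j,\psi_j,\sigma_j,G_j,\Pi_j,\zeta_j,\Xi_j,F_j$. Put $x_j(t):=\bar\Phi_t(a_j)$. Then $F_j=\nabla\bar\Phi_t(a_j)$, and~\eqref{eq:ubar} gives $\bar\Phi_t(a_j+y)=x_j+F_jy+O(L^{1/2})$ for $y\in Q_L$. The sets
\[Z_j^k(t):=x_j+F_j(1-k\rho)Q_L,\qquad k\ge1,\]
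and their periodic images are thus far apart for distinct $j$.

The field $p_j(y):=\bar u(t,x_j)+E_jy-\bar u(t,x_j+y)$ is divergence-free. It is the divergence of the skew-symmetric field
\[\bar\Pi_j(y):=\int_0^1s^{d-2}\big(p_j(sy)\otimes y-y\otimes p_j(sy)\big)\,ds,\]
and $L^{-2}|\bar\Pi_j|+L^{-1}|\nabla\bar\Pi_j|+|\nabla p_j|\lesssim L^{-1/2}$ for $|y|\le dL$. Choose a cut-off $\eta$ supported in $(1-\rho)Q_L$, equal to $1$ on $(1-2\rho)Q_L$, with $|\nabla^k\eta|\lesssim(\rho L)^{-k}$ for $k\le2$. Set $\eta_j:=\eta(F_j^{-1}\cdot)$ and
\[u':=\bar u+\sum_j\Div\big(\eta_j(\Pi_j+\bar\Pi_j)\big)(\cdot-x_j),\qquad\sigma':=\bar\sigma+\sum_j\Div(\eta_j\zeta_j)(\cdot-x_j),\]
where the sums are extended periodically. By skew-symmetry, $\Div u'=0$ and $-\Div\sigma'=f$. We let $\Pc'_t$ be the image of $\Pc^N$ under the flow of $\chi*u'$. On $Z_j^2$ we have exactly
\begin{equation}\label{eq:exact}
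u'=\dot x_j+u_j(\cdot-x_j),\qquad\sigma'=\sigma_j(\cdot-x_j)+\bar\sigma-\fint\sigma_j.
\end{equation}

\step2 Particles in the cells.\\
Call $j$ \emph{good} if $\int_0^{T_0}\Xi_j\le c\rho$. By Proposition~\ref{prop:sublin}, this fails with probability $O(\rho)$. A trajectory $y(t)$ of the $j$th cell dynamics satisfies
\[\big|\tfrac d{dt}F_j^{-1}y\big|=\big|F_j^{-1}(\chi*\psi_j)(y)\big|\lesssim L\,\Xi_j.\]
So, if $j$ is good and $c$ is small, a curve $x_j+y$ that belongs to $Z_j^4$ at some time belongs to $Z_j^3$ at all times. By~\eqref{eq:exact} it is then a trajectory of $\chi*u'$.

By the finite range assumption, $\Pc^N$ coincides in $Z_j^1(0)$ with the translated initial configuration of the cell. Hence, for good $j$ and all $t$, the set $\Pc_t'$ coincides in $Z_j^4(t)$ with the translated configuration of the cell, and the two viscosities coincide in $Z_j^5(t)$. The expected number of particles that do not start in $Z_j^6(0)$ for a good $j$ is $O(\rho N^d)$. The other particles stay in $Z_j^5$, and Theorem~\ref{th:cor} applies to them. This proves the last assertion.

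\step3 Error estimates.\\
Expanding the derivatives and using $\rho^{-2}L^{-1/2}\le1$, we find
\[[G']_2\lesssim1+g_1+g_2,\qquad g_1:=\sum_j\one_{Z_j^1+B}\,[G_j]_2(\cdot-x_j),\qquad g_2:=\rho^{-2}\sum_j\one_{Z_j^1+B}\,\Xi_j.\]
By Theorem~\ref{th:cor} and Proposition~\ref{prop:sublin},
\[\Big(\E\fint g_1^q\Big)^\frac1q\lesssim q^\frac23,\qquad\Big(\E\fint g_2^{4d}\Big)^\frac1{4d}\lesssim L^{-\gamma_0/2}.\]
By the maximal inequality, $\Lambda[G']\le\Lambda_1+\Lambda_2$, where $\Lambda_1,\Lambda_2$ obey the same bounds as $g_1,g_2$. Since $\Lambda\one_{\Lambda>A}\le2\Lambda_1\one_{\Lambda_1>A/2}+2\Lambda_2$, we get $\E\|\Lambda\one_{\Lambda>A}\|\lesssim L^{-\gamma_0/2}$.

On $Z_j^5$ with $j$ good, \eqref{eq:exact} and Step~2 give $|\Rc_{\Pc'_t}G'|\lesssim\Xi_j+\mathfrak e$. The unit neighborhood of the remaining set has expected relative volume $O(\rho)$, and on that set we use $|\Rc_{\Pc_t'}G'|\lesssim|G'|$. H\"older's inequality then yields $\E\|\Rc_{\Pc_t'}G'\|\lesssim\rho^{1/4}+\mathfrak e$. This proves the bound on $r$.

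Finally, $\|g_1\|\lesssim1$ surely, so $\|\nabla u'\|\le C+C\|g_2\|$. Likewise $\|u'-\bar u\|\lesssim L(1+\|g_2\|)$. The two remaining bounds follow once $CT_0\le\frac12$.
\end{proof}

We compare this motion with the true dynamics, for which $\mathfrak d(0)=0$. Proposition~\ref{prop:stab} applies on an event $\Omega_0$ with $\Pm[\Omega_0^c]\lesssim L^{-\gamma}$, and gives
\begin{equation}\label{eq:final}
\E\big[\one_{\Omega_0}\Ec(t)\big]\lesssim e^{C(\log L)^{3/4}}\big(L^{-\gamma}+\mathfrak e\big).
\end{equation}

\subsection{Proof of Theorem~\ref{th:law}}
Changing a history at the single time $t$ does not affect the configurations. Our estimates hold at every time, so we may give $E(t)$ any value $E_0\in\Md_0^\Sym$ with $|E_0|\le1$. In this way, bounds on the mean stress $2\BB_{L,t}[E]E_0$ become bounds on the full tensor. Jensen's inequality and Lemma~\ref{lem:stress} give $\Id\le\BB_{L,t}[E]\le C\Id$.

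\step1 Proof of~(i).\\
Apply Proposition~\ref{prop:patch} with $f=0$, $\bar u=E(t)x$, and $\bar\sigma=2\,\E\BB_{L,t}[E]E(t)^\Sym$, so that $\mathfrak e=0$. As $\fint\sigma'=\bar\sigma$, Proposition~\ref{prop:stab}(iii) and~\eqref{eq:final} give
\[\big|\E\BB_{N,t}[E]-\E\BB_{L,t}[E]\big|\lesssim L^{-\gamma/2}\qquad\text{for all $N\ge L^2$.}\]
Hence $\E\BB_{L,t}[E]$ converges at this rate to a limit $\Bb_t[E]$. The fluctuations of $\BB_{L,t}[E]$ are bounded in Proposition~\ref{prop:sublin}.

\step2 Proof of~(ii).\\
Apply Proposition~\ref{prop:stab} to the two cell dynamics with the same $\omega$ and with histories $E,E'$, both set equal to $E_0$ at time $t$. By~\eqref{eq:tail},
\[\E\big|\BB_{L,t}[E]-\BB_{L,t}[E']\big|\lesssim A\int_0^te^{CA(t-s)}|E(s)-E'(s)|\,ds+Ae^{CA-A^{3/2}/C}.\]
The last term is $O(e^{-A})$, and we let $L\uparrow\infty$.

\step3 Proof of~(iii).\\
Use the cell dynamics for $(\delta',\phi')$ as the comparison motion for the cell dynamics for $(\delta,\phi)$. On a given configuration, the two viscosities differ only inside particles with gap below $2\delta$. The counting argument in the proof of Theorem~\ref{th:cor} uses only the moment bounds and the initial separation, so it applies to the comparison motion with the threshold $\frac52\delta$. By H\"older's inequality, $\E\|\Rc_{\Pc_s'}G'_s\|\le C\exp(-\frac1Ct^{-3/2})$ for $s\le t$. We conclude by Proposition~\ref{prop:stab} and~\eqref{eq:tail} with $A=1/t$.\qed

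\subsection{Proof of Theorem~\ref{th:hom}}
We first solve the limit system, and then prove convergence to any of its solutions.

\step1 Existence.\\
Let $\theta(t):=\frac34-(C_*+1)t$, and decrease $T_0$ so that $\theta\ge\frac12$. Let $\mathcal K$ be the closed convex subset of $C([0,T_0];C^1(\T^d))^d$ made of the divergence-free fields $w$ with zero mean such that
\[|\nabla w|\le1,\qquad|\nabla w(t,x)-\nabla w(t,y)|\le|x-y|^{\theta(t)}.\]
For $w\in\mathcal K$, define $\bb_w$ by the second line of~\eqref{eq:macro}, with $w$ in place of $\bar u$. Let $\mathcal Tw$ solve the first line with viscosity $\bb_w$.

Two trajectories of $w$ that are at distance $\ell\le1$ at time $t$ were at distance at most $2\ell$ before. Theorem~\ref{th:law}(ii) with $A=\log(e/\ell)$ then shows that the corresponding values of $\bb_w(t)$ differ by at most
\[CA\int_0^te^{C_*A(t-s)}\ell^{\theta(s)}\,ds+C\ell\,\lesssim\,\ell^{\theta(t)}A\int_0^te^{-A(t-s)}\,ds+\ell\,\lesssim\,\ell^{\theta(t)}.\]
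By the Schauder estimate for Stokes systems with H\"older coefficients~\cite{GM82}, we obtain $\|\nabla\mathcal Tw(t)\|_{C^{\theta(t)}}\lesssim\|f\|_{\Ld^\infty}$. So $\mathcal T$ maps $\mathcal K$ into itself if $c$ is small.

For $s\le t$ we have $\Bb_s[E]=\Bb_t[E\one_{[0,s]}]$, since particles are at rest when the history vanishes. By Theorem~\ref{th:law}(ii), $\Bb_t[E]$ is therefore uniformly continuous in $(t,E)$, for the $\Ld^1$ distance on histories. Thus the fields $\bb_w$ are equicontinuous on $[0,T_0]\times\T^d$, and they depend continuously on $w$ in the uniform norm. The energy estimate, interpolated with the uniform $C^{1,1/2}$ bound, shows that $\mathcal T$ is continuous with relatively compact image. Schauder's fixed point theorem gives a solution, which belongs to the stated class if $c$ is small.

\step2 Convergence and uniqueness.\\
Let $\bar u$ be any solution in the stated class. As $C_*T_0\le\frac14$, Theorem~\ref{th:law}(ii) with the same choice of $A$ shows that $\bb(t)$ is bounded in $C^{1/5}$. Hence so is $\bar\sigma:=2\bb\D(\bar u)-\bar P\Id$, if $\bar P$ has zero mean.

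Apply Proposition~\ref{prop:patch} to the rescaled fields $N\bar u(t,\frac\cdot N)$ and $\bar\sigma(t,\frac\cdot N)$, with $L=\lfloor\sqrt N\rfloor$. By Theorem~\ref{th:law}(i), $\mathfrak e\lesssim(L/N)^{1/5}+L^{-\gamma}$, so the right-hand side of~\eqref{eq:final} is bounded by a positive power of $\e$. The fields $u_\e$ and $\bar u$ are surely bounded in $H^1(\T^d)$. Proposition~\ref{prop:stab}(ii) then yields, with a smaller $\gamma$,
\[\E\,\|u_\e(t)-\bar u(t)\|_{\Ld^1(\T^d)}\lesssim\E\big[\one_{\Omega_0}\Ec(t)\big]+\tfrac LN+\Pm[\Omega_0^c]\lesssim\e^\gamma.\]
Interpolating with the $H^1$ bound gives the estimate in $\Ld^2$, again with a smaller $\gamma$. As $u_\e$ does not depend on $\bar u$, the solution $\bar u$ is unique.

It remains to count the particles that are not rigid. On $\Omega_0$, let $\xi$ be a defect function at time $t$. The map $\Theta_t$ is a bijection from $\Pc_t'$ onto $\Pc_t$. By Lemma~\ref{lem:straight}, if $\Theta_t(x)$ is not rigid, then $\gap(x)<\frac52\delta$, or else $x$ is isolated and $\xi(x)>c_1$. Particles of the first kind are counted in Proposition~\ref{prop:patch}. Those of the second kind occupy disjoint unit balls on which $\xi\gtrsim1$, so there are at most $CN^d\|\xi\|^2\le CN^d\|\xi\|$ of them per period. Minimizing over $\xi$ and using~\eqref{eq:final} concludes the proof.\qed

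\end{document}
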